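\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage{natbib}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{assu}{Assumption}
\newtheorem{rema}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Low-degree hardness implies hardness for adaptive linear queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bounds on the low-degree likelihood ratio are widely used as evidence that a testing problem is hard, but few classes of algorithms are known to obey them. We determine what such a bound implies for algorithms that make exact, adaptively chosen linear queries to the data and are otherwise unrestricted. In every Gaussian additive model, if the degree-$D$ advantage is at most $\varepsilon\le1$, then reliable detection takes $\Omega(D^2/\varepsilon^2)$ queries. This order cannot be improved. For entry queries and permutation-invariant signals in $\RR^N$, the bound rises to $D\sqrt N/\varepsilon$, up to logarithmic factors in the bound and in the signal strength. Sparse PCA shows that this too is tight up to logarithms.
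\end{abstract}

\section{Introduction}

The low-degree method has become a standard way to predict where high-dimensional inference turns hard \citep{hs17,hopkins18,kwb19,wein25}. One computes how well polynomials of degree $D$ separate two hypotheses and, if they do poorly, concludes that other algorithms will also do poorly. This last step is a conjecture, and some general forms of it are false \citep{hw21,bhjk25}. It is therefore a basic open problem to identify the algorithms that a low-degree bound provably rules out \citep{wein25,hkklmt26}.

We settle this problem for \emph{adaptive linear query} algorithms in Gaussian additive models. Such an algorithm repeatedly chooses a linear functional of the data, sees its exact value, and may do any computation before choosing the next one. Power iteration, approximate message passing, gradient methods on quadratic objectives and adaptive sketches all have this form. The usual heuristic for these methods replaces each step by a polynomial. It needs well-behaved steps, and the resulting degree is exponential in their number.

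We observe $Y\in\RR^N$ and wish to test
\begin{equation}\label{eq:model}
\PP_0:\ Y=G\qquad\text{against}\qquad\PP_\pi:\ Y=X+G,
\end{equation}
where $G$ is standard Gaussian and $X\sim\pi$ is independent of $G$. Let $X'$ be an independent copy of $X$, let $Q=\ip X{X'}$, and put
\begin{equation}\label{eq:ld}
\ell_j=\frac{\E Q^j}{j!}=\frac{\|\E X^{\otimes j}\|^2}{j!},\qquad
\Lambda^2=\sum_{j=1}^D\ell_j,\qquad
\varepsilon^2=\sum_{j=2}^D\ell_j\le\Lambda^2 .
\end{equation}
The squared norm of the degree-$D$ likelihood ratio is $1+\Lambda^2$ \citep[Theorem 2.6]{kwb19}, and $\Lambda$ is called the degree-$D$ advantage. Our main result, Theorem~\ref{theo:main}, shows that for even $D$ a test of level $\alpha$ based on $m$ adaptive linear queries has power at most
\[
\sqrt{(1+2\Lambda^2)\,\alpha}+\frac{4\varepsilon\sqrt m}{D}.
\]
It needs no symmetry of $\pi$, no added noise, and no slack in the signal strength.

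As an illustration, consider an $n\times n$ spiked Wigner matrix whose spike has bounded, centered, independent entries. Above the spectral threshold, power iteration detects the spike with $O(n\log n)$ linear queries. Below it, exhaustive search still succeeds for some priors. Our bound shows that at every signal strength below the threshold, and for every such prior, detection takes $\Omega(n^2)$ adaptive linear queries, and hence $\Omega(n)$ matrix--vector products.

Section~\ref{sec:method} develops the likelihood inequalities behind these results. Section~\ref{sec:bounds} states the query lower bounds and shows that the main one is optimal. Section~\ref{sec:examples} applies them to the spiked Wigner model and to sparse PCA. All proofs are in the Appendix.

\subsection{Related work}

The closest general result is due to \citet{bbhls21}, who show that low-degree bounds and statistical query bounds are nearly equivalent. A statistical query is answered with an adversarial error, which can erase any signal below the noise level. Our answers are exact, so weak signals accumulate and can steer later queries. \citet{hkklmt26} show that low-degree bounds, after adding noise, rule out certain classes of symmetric statistics. \citet{fp22} relate the low-degree norm in \eqref{eq:model} to a second moment restricted to small overlaps, and derive barriers for local Markov chains. The quantity $\E\psi_B(Q)$ below is a close relative of their Franz--Parisi criterion. For particular low-rank models, approximate message passing has been compared with first-order methods that run for a constant number of steps \citep{cmw20}, and with low-degree estimators \citep{mw25,fjsw26}.

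Lower bounds against adaptive queries have mostly been proved one model at a time. \citet{ser18} treat matrix--vector queries for PCA, \citet{kw23} treat adaptive linear measurements of a low-rank matrix, and a recent preprint \citep{tensor26} treats vector contractions of a spiked tensor. \citet{rs20} and \citet{hmp24} study edge queries for planted cliques and dense subgraphs, and \citet{mvw24} analyze low-degree tests that use non-adaptive edge queries. To our knowledge, no earlier theorem converts a degree-$D$ bound for a general prior into a lower bound, growing with $D$, against exact adaptive linear queries.

Our proof is a conditional second moment argument in the tradition of \citet{bmvvx18} and \citet{pwbm18}. It follows the posterior in continuous time, as in stochastic localization \citep{eldan13}. Spreading each query over a unit time interval is also used in \citep{tensor26}. In pseudorandomness, \citet{fk18} prove a result of a similar spirit: bounded independence plus noise fools read-once branching programs.

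\section{Censored likelihoods for adaptive queries}\label{sec:method}

We first fix the class of algorithms and the one condition that we place on the prior throughout.

\begin{defi}\emph{(Query algorithm)}
An algorithm with $m$ linear queries has a random seed independent of $(X,G)$. At step $t=1,\dots,m$, it chooses $v_t\in\RR^N$ as a measurable function of the seed and the earlier answers, and receives $\ip{v_t}Y$. The \emph{transcript} consists of the seed and all answers. If every $v_t$ is a coordinate vector, we speak of \emph{entry queries}.
\end{defi}

\begin{assu}\emph{(Moments)}\label{assu:mom}
All moments of $\pi$ are finite.
\end{assu}

\begin{rema}
If $Y$ is an $n\times n$ matrix, then a value $u^\top Yv$ is one linear query and a product $Yv$ is $n$ linear queries.
\end{rema}

We may assume that $m\le N$ and that the queries are orthonormal vectors $W_1,\dots,W_m$. To arrange this, apply Gram--Schmidt and replace each redundant query by a new one, until the whole space is exhausted. This can only enlarge the span of the queries and the information in the transcript, and entry queries can be kept as entry queries. We write $\PP_x$ for the law given $X=x$.

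\subsection{Queries without adaptivity}

Suppose first that the projection $\Pi$ onto the span of the queries is fixed in advance. The transcript is then a Gaussian additive model with signal $\Pi X$. After discarding signals with $\|\Pi X\|^2>D/2$, the second moment of the likelihood ratio is an average of $\exp\ip{\Pi X}{\Pi X'}$ over a range where the exponential is comparable to its Taylor polynomial of degree $D$. Moreover, the moment tensors of $\Pi X$ are projections of those of $X$, so \eqref{eq:ld} controls them.

With adaptive queries, $\Pi$ depends on both the signal and the noise. The second moment no longer has this form, and the algorithm may also learn to aim $\Pi$ at the signal. We need to control both effects.

\subsection{Controlling the likelihood via censoring}

We reveal each answer gradually. Let $b_1,\dots,b_m$ be independent Brownian bridges on $[0,1]$, set $\xi_0=0$, and for $s\in[t-1,t]$ let
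\[
\xi_s=\xi_{t-1}+(s-t+1)\ip{W_t}Y+b_t(s-t+1).
\]
Let $\FF_s$ be generated by the seed and $(\xi_u)_{u\le s}$, so that $W_t$ is $\FF_{t-1}$-measurable. Define
\[
a_s(x)=\ip{W_{\lceil s\rceil}}x,\qquad
\Pi_s=\int_0^sW_{\lceil u\rceil}W_{\lceil u\rceil}^\top\,du,\qquad
R_s(x,x')=x^\top\Pi_sx',\qquad A_s(x)=R_s(x,x).
\]
Then $0\preceq\Pi_s\preceq I$, and $\Pi_m$ is the projection onto the span of the queries. We call $A_s(x)$ the \emph{energy} captured by time $s$.

By induction on $t$, given $\FF_{t-1}$, the part of $G$ orthogonal to $W_1,\dots,W_{t-1}$ is standard Gaussian under $\PP_x$. Hence $\xi$ is a Brownian motion with drift $a_s(x)$ under $\PP_x$. The density of $\PP_x$ with respect to $\PP_0$ on $\FF_s$ is therefore
\[
L_s(x)=\exp\Big(\int_0^sa_u(x)\,d\xi_u-\tfrac12A_s(x)\Big).
\]
Since $|a_s(x)|\le\|x\|$, this is a square-integrable $\PP_0$-martingale. Expanding $A_s(x_1+\dots+x_q)$ gives
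\begin{equation}\label{eq:prod}
\prod_{a=1}^qL_s(x_a)=L_s(x_1+\dots+x_q)\,\exp\Big(\sum_{a<b}R_s(x_a,x_b)\Big).
\end{equation}
We fix $B>0$ and censor the signal $x$ once $A_s(x)$ exceeds $B$. Two uncensored signals satisfy $R_s(x,x')\le B$ by Cauchy--Schwarz. By itself, this only bounds the second moment by $e^B$.

\subsection{A first-order correction}

The product $L_s(x)L_s(x')$ has drift $L_s(x)L_s(x')\,dR_s$ under $\PP_0$. We cancel this drift by adding the part of the overlap that has not yet been observed:
\begin{equation}\label{eq:U}
U_s(x,x')=L_s(x)L_s(x')\big(1+x^\top(I-\Pi_s)x'\big).
\end{equation}
As with the augmentation term of a doubly robust estimating equation \citep{rrz94}, the remaining drift is of second order. The added term is a positive semidefinite kernel, so it can only increase a second moment, whichever signals have been censored. On the other hand, \eqref{eq:prod} shows that uncensored signals satisfy $U_s(x,x')\le L_s(x+x')\,\psi_B(\ip x{x'})$, where
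\begin{equation}\label{eq:psi}
\psi_B(u)=\sup_{r\le B}e^r(1+u-r)=
\begin{cases}e^u,&u\le B,\\ e^B(1+u-B),&u>B.\end{cases}
\end{equation}
The $\PP_0$-mean of this upper bound does not depend on the algorithm. These observations lead to the following result.

\begin{prop}\label{prop:key}
Under Assumption~\ref{assu:mom}, the following hold for every $B>0$ and every algorithm with $m$ linear queries.
\begin{enumerate}
\item[(i)] Let $\varpi$ be a finite measure on $\RR^N$ with finite moments, $q\ge2$ an integer, and $T\le m$ a stopping time. With $B'=\binom q2B$,
\[
\E_0\bigg[\Big(\int L_T(x)1\{A_T(x)\le B\}\,\varpi(dx)\Big)^q\bigg]
\le\int\psi_{B'}\Big(\sum_{a<b}\ip{x_a}{x_b}\Big)\,d\varpi^{\otimes q}.
\]
\item[(ii)] The captured energy satisfies
\[
\E_\pi[A_m(X)\wedge B]\le\sqrt{2m\,\E[\psi_B(Q)-1-Q]}.
\]
\end{enumerate}
\end{prop}

Part (i) says that the transcript is uninformative unless the signal gets censored. Part (ii) says that censoring is unlikely. The next two lemmas connect these bounds to testing and to \eqref{eq:ld}. We write $\mathrm{TV}$ for the total variation distance between the laws of the transcript under $\PP_0$ and $\PP_\pi$.

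\begin{lemm}\label{lemm:test}
Suppose that $\PP_\pi(A_m(X)>B)\le p$ and $\E\psi_B(Q)\le1+\chi^2$. Then, for every event $\mathcal E$ determined by the transcript,
\begin{equation}\label{eq:test}
\PP_\pi(\mathcal E)\le p+\sqrt{(1+\chi^2)\,\PP_0(\mathcal E)},\qquad
\mathrm{TV}\le\tfrac12\Big(p+\sqrt{\chi^2+2p}\Big).
\end{equation}
\end{lemm}

\begin{lemm}\label{lemm:poly}
If $D\ge2$ is even and $0<B\le D/2$, then $\psi_B(u)\le1+u+2\sum_{j=2}^Du^j/j!$ for all $u\in\RR$.
\end{lemm}

\section{Query lower bounds}\label{sec:bounds}

We can now state our main result.

\begin{theo}\label{theo:main}
Let Assumption~\ref{assu:mom} hold, let $D\ge2$ be even, and define $\Lambda$ and $\varepsilon$ by \eqref{eq:ld}. For every algorithm with $m$ adaptive linear queries, \eqref{eq:test} holds with
\[
p=\frac{4\varepsilon\sqrt m}{D},\qquad\chi^2=2\Lambda^2 .
\]
Moreover, with $\PP_\pi$-probability at least $1-p$, the projection of $X$ onto the span of the queries has squared norm at most $D/2$.
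\end{theo}

Consider a sequence of problems. If $\Lambda=O(1)$, then no algorithm with $m\le D^2/(64\varepsilon^2)$ queries has both error probabilities tending to zero. If $\Lambda=o(1)$ and $m=o(D^2/\varepsilon^2)$, then no algorithm does asymptotically better than guessing. These are the two conclusions that the low-degree method is usually used to predict.

\begin{rema}\label{rema:est}
The theorem also limits estimation. A unit vector $\widehat X$ computed from the transcript can be treated as one more query, so
$\PP_\pi(\ip{\widehat X}X^2>D/2)\le4\varepsilon\sqrt{m+1}/D$.
\end{rema}

\subsection{Optimality}

No general statement can improve on the order $D^2/\varepsilon^2$.

\begin{prop}\label{prop:opt}
Let $D\ge2$ be even and $e^{-D}\le\delta\le1$. There is a prior with $\Lambda=\varepsilon\le\delta$ for which $\lceil2\cdot10^4D^2/\delta^2\rceil$ non-adaptive queries give a test whose two error probabilities sum to at most $e^{-D}$.
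\end{prop}

\subsection{Entry queries under symmetry}

The bound in Theorem~\ref{theo:main} cannot grow with $N$, because the signal might lie in a small known subspace. Symmetry excludes this. The following condition holds for any prior on the off-diagonal entries of a matrix that is invariant under relabeling the indices.

\begin{assu}\emph{(Symmetry)}\label{assu:sym}
The prior $\pi$ is invariant under a group of coordinate permutations that acts transitively on $\{1,\dots,N\}$.
\end{assu}

For an integer $q\ge2$, let
\[
\varepsilon_q^2=\sum_{j=2}^Dj(j-1)(q-1)^{j-2}\ell_j .
\]
Multiplying $X$ by $c$ multiplies $\ell_j$ by $c^{2j}$. Thus $\varepsilon_q$ is controlled by a low-degree bound for a signal that is stronger by a factor of order $\sqrt q$.

\begin{theo}\label{theo:entry}
Let Assumptions~\ref{assu:mom} and~\ref{assu:sym} hold, let $D\ge4$ be even, and let $q\ge2$ be an integer. For every algorithm with $m$ adaptive entry queries, the conclusions of Theorem~\ref{theo:main} hold with $\chi^2=2\Lambda^2$ and
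\[
p=2q^2\Big(\frac{2N}m\Big)^{1/q}\frac{m\,\varepsilon_q}{D\sqrt N}.
\]
In particular, if $q\ge\log(2N)$, then $p\le2eq^2m\varepsilon_q/(D\sqrt N)$.
\end{theo}

\begin{rema}
These are bounds on queries and do not give superpolynomial bounds on running time. For an $n\times n$ matrix and $\varepsilon$ of constant order, Theorem~\ref{theo:main} gives $\Omega(D^2/n)$ matrix--vector products, which is informative only when $D\gg\sqrt n$. We do not know whether a stronger symmetry assumption extends Theorem~\ref{theo:entry} to all linear queries.
\end{rema}

\section{Examples}\label{sec:examples}

\subsection{The spiked Wigner model}

Equip the symmetric $n\times n$ matrices with the inner product $\ip M{M'}=\operatorname{tr}(MM')/2$. Then $G$ is a GOE matrix with off-diagonal variance one. Let $X=\lambda xx^\top/\sqrt n$, where the $x_i$ are drawn independently from a fixed bounded distribution with mean zero and variance one.

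For $\lambda>1$, the top eigenvalue separates from the bulk \citep{fp07}, and power iteration detects the spike with $O(n\log n)$ linear queries. For sufficiently sparse priors, detection from the full matrix remains possible at some $\lambda<1$ \citep{bmvvx18}.

\begin{coro}\label{coro:wigner}
Fix $0<\lambda<1$. There is a constant $c>0$, depending on $\lambda$ and the law of $x_1$, such that no test based on at most $cn^2$ adaptive linear queries has both error probabilities tending to zero. Every unit vector $\hat u$ computed from $o(n^2)$ such queries satisfies $(\hat u^\top x)^2/n\to0$ in probability.
\end{coro}

\subsection{Sparse PCA}

Now let $N=\binom n2$ and $X_{ij}=\mu x_ix_j$ for $i<j$. The $x_i$ are independent, equal to $+1$ and $-1$ with probability $k/(2n)$ each, and zero otherwise. Put $\lambda^2=\mu^2k^2/n$, so that the spectral threshold is again $\lambda=1$. Below this threshold, low-degree tests fail up to a degree of about $\mu^{-2}$ \citep{dkwb24}. The Appendix proves the version of this bound that we use.

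\begin{coro}\label{coro:sparse}
There are absolute constants $c,C>0$ such that the following hold for $n\ge3$.
\begin{enumerate}
\item[(a)] If $\lambda^2,\mu^2\le c$, then $\mathrm{TV}\le1/2$ for every algorithm with at most $c\,n^2/(k^4\mu^8)$ adaptive linear queries.
\item[(b)] If $\lambda^2,\mu^2\le c/\log n$, then $\mathrm{TV}\le1/2$ for every algorithm with at most $c\,n^2/(k^2\mu^4\log^3n)$ adaptive entry queries.
\item[(c)] If $C\log n/k\le\mu^2\le1$, then $O(n^2\log^2n/(k^2\mu^4))$ non-adaptive entry queries give a test with error probabilities tending to zero.
\end{enumerate}
\end{coro}

Part (c) is the usual scan over a submatrix, as in \citet{rs20} and \citet{hmp24}; the latter obtain the analogous rate for planted dense subgraphs. Part (b) uses only the low-degree bound and symmetry. Together they show that Theorem~\ref{theo:entry} is tight up to logarithmic factors.

\newpage
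\appendix
\begin{center}\huge Appendix\end{center}

\section{Proof of Proposition~\ref{prop:key}}

\begin{proof}[Proof of (i)]
Let $\nu(dx)=L_T(x)1\{A_T(x)\le B\}\,\varpi(dx)$, let $Z$ be its total mass, and let $\bar x=\int x\,\nu(dx)$. By optional stopping, $\E_0L_T(x)=1$ for every $x$. Hence $\int(1+\|x\|)\,d\nu$ is finite almost surely. Write
\[
S=\sum_{a<b}\ip{x_a}{x_b},\qquad R=\sum_{a<b}R_T(x_a,x_b).
\]
Since $\Pi_T\preceq I$,
\[
\int(S-R)\,d\nu^{\otimes q}=\binom q2Z^{q-2}\,\bar x^\top(I-\Pi_T)\bar x\ge0 .
\]
If $A_T(x_a)\le B$ for all $a$, then $R\le B'$. By \eqref{eq:prod}, \eqref{eq:psi} and $\psi_{B'}>0$, we thus have
\begin{align*}
Z^q\le\int(1+S-R)\,d\nu^{\otimes q}
&=\int L_T\Big(\sum_ax_a\Big)\,e^R(1+S-R)\prod_a1\{A_T(x_a)\le B\}\,d\varpi^{\otimes q}\\
&\le\int L_T\Big(\sum_ax_a\Big)\,\psi_{B'}(S)\,d\varpi^{\otimes q}.
\end{align*}
Taking expectations under $\PP_0$ proves the claim.
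\end{proof}

\begin{proof}[Proof of (ii)]
Fix $x$ and $x'$, and abbreviate $u=\ip x{x'}$ and $R_s=R_s(x,x')$. By \eqref{eq:prod}, the process \eqref{eq:U} equals $L_s(x+x')g(R_s)$, where $g(r)=e^r(1+u-r)$. We have $g'(r)=e^r(u-r)$ and $dR_s=a_s(x)a_s(x')\,ds$, so
\[
dU_s=g(R_s)\,dL_s(x+x')+L_s(x)L_s(x')\,(u-R_s)\,a_s(x)a_s(x')\,ds .
\]
The first term is a $\PP_0$-martingale increment, because $g(R_s)$ is bounded.

Let $\sigma=m\wedge\inf\{s:A_s(x)\vee A_s(x')>B\}$. This is a stopping time, since the energies on $[t-1,t]$ are $\FF_{t-1}$-measurable. The energies are continuous and nondecreasing. Hence, for $s\le m$, we have $s\le\sigma$ exactly when both energies at time $s$ are at most $B$. In particular $R_\sigma\le B$, and so $\E_0U_\sigma\le\psi_B(u)$. As $U_0=1+u$, it follows that
\begin{equation}\label{eq:pair}
\E_0\int_0^\sigma L_s(x)L_s(x')\;x^\top(I-\Pi_s)x'\;a_s(x)a_s(x')\,ds\le\psi_B(u)-1-u .
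\end{equation}

We integrate \eqref{eq:pair} against $\pi\otimes\pi$. Fubini's theorem applies, because $\E_0[L_s(x)L_s(x')1\{s\le\sigma\}]\le e^B$ and the other factors are bounded by $\|x\|^2\|x'\|^2$ in absolute value. Put
\[
y_s=\int a_s(x)\,x\,L_s(x)1\{A_s(x)\le B\}\,\pi(dx),\qquad\kappa^2=\E[\psi_B(Q)-1-Q].
\]
We obtain
\begin{equation}\label{eq:quad}
\int_0^m\E_0\big[y_s^\top(I-\Pi_s)y_s\big]\,ds\le\kappa^2 .
\end{equation}
Let $w(s)=\lceil s\rceil-s$. Orthonormality of the queries gives $I-\Pi_s\preceq I$ and $I-\Pi_s\succeq w(s)W_{\lceil s\rceil}W_{\lceil s\rceil}^\top$. Also, by a change of measure,
\[
f(s):=\E_0\ip{W_{\lceil s\rceil}}{y_s}=\E_\pi\big[a_s(X)^2\,1\{A_s(X)\le B\}\big].
\]
Thus \eqref{eq:quad} and Jensen's inequality yield $\int_0^mwf^2\le\kappa^2$.

On each interval $(t-1,t]$, the variable $a_s(X)$ does not depend on $s$, so both $f$ and $w$ are nonincreasing there. Chebyshev's integral inequality gives $\int_{t-1}^twf\ge\frac12\int_{t-1}^tf$. Summing over $t$ and using Cauchy--Schwarz,
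\[
\E_\pi[A_m(X)\wedge B]=\int_0^mf\le2\int_0^mwf\le2\Big(\frac m2\Big)^{1/2}\kappa=\sqrt{2m}\,\kappa .\qedhere
\]
\end{proof}

\section{Proofs of Lemmas~\ref{lemm:test} and~\ref{lemm:poly}}

\begin{proof}[Proof of Lemma~\ref{lemm:test}]
Let $Z=\int L_m(x)1\{A_m(x)\le B\}\,\pi(dx)$ and $p_*=\PP_\pi(A_m(X)>B)\le p$. Then $\E_0Z=1-p_*$ and
\[
\PP_\pi(\mathcal E)\le p_*+\E_0[Z1_{\mathcal E}].
\]
Proposition~\ref{prop:key}(i) with $q=2$ gives $\E_0Z^2\le1+\chi^2$, and the first claim follows by Cauchy--Schwarz. For the second, note that $\E_0(Z-1)^2\le\chi^2+2p_*$ and
\[
\PP_\pi(\mathcal E)-\PP_0(\mathcal E)\le p_*+\E_0(Z-1)_+=\tfrac12\big(p_*+\E_0|Z-1|\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemm:poly}]
Let $P(u)=\sum_{j=2}^Du^j/j!$. We must show that $\psi_B(u)-1-u\le2P(u)$.

For $u\le0$, Taylor's theorem and the evenness of $D$ give $0\le e^u-1-u\le P(u)$.

For $0\le u\le B$, each term $u^j/j!$ with $j\ge D$ is at most half of the preceding one. Hence
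\[
\sum_{j>D}\frac{u^j}{j!}\le\frac{u^D}{D!}\le P(u),\qquad
\sum_{j\ge D}\frac{u^j}{j!}\le\frac{u^{D-1}}{(D-1)!}\le P'(u).
\]
That is, $e^u-1-u\le2P(u)$ and $e^u-1\le2P'(u)$.

For $u>B$, the function $\psi_B(u)-1-u$ is affine with slope $e^B-1\le2P'(B)$. It is at most $2P$ at $u=B$, and $2P$ is convex on $[0,\infty)$, so the inequality persists.
\end{proof}

\section{Proof of Theorem~\ref{theo:main}}

\begin{proof}
Take $B=D/2$. Lemma~\ref{lemm:poly} gives $\E[\psi_B(Q)-1-Q]\le2\varepsilon^2$, and therefore $\E\psi_B(Q)\le1+\ell_1+2\varepsilon^2\le1+2\Lambda^2$. By Markov's inequality and Proposition~\ref{prop:key}(ii),
\[
\PP_\pi(A_m(X)>B)\le\frac{\E_\pi[A_m(X)\wedge B]}B\le\frac{2\varepsilon\sqrt m}{D/2}=p .
\]
Since $A_m(X)=\|\Pi_mX\|^2$, this is the last claim of the theorem. The other claims follow from Lemma~\ref{lemm:test}.
\end{proof}

\section{Proof of Proposition~\ref{prop:opt}}

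\begin{proof}
Put $\beta=100D$, $M=\lceil e^{10D}\rceil$ and $N=\lceil2\beta^2/\delta^2\rceil$. Draw $x_1,\dots,x_M$ independently and uniformly from $\{\pm\sqrt{\beta/N}\}^N$. Let $X=\pm x_a$, with a uniform sign and a uniform index $a$. The odd moments of $Q$ vanish, so $\Lambda=\varepsilon$. Separating equal and unequal indices, the mean of $\varepsilon^2$ over the choice of $x_1,\dots,x_M$ is at most
\[
\frac1M\sum_{j=0}^D\frac{\beta^j}{j!}+\cosh^N(\beta/N)-1
\le(100e)^De^{-10D}+e^{\beta^2/(2N)}-1
\le e^{-4D}+e^{\delta^2/4}-1\le\delta^2 .
\]
Fix a choice with $\varepsilon\le\delta$. Read all $N$ coordinates, and reject $\PP_0$ if $\max_a|\ip{x_a}Y|\ge\beta/2$. As $\|x_a\|^2=\beta$, the two error probabilities sum to at most $(2M+1)e^{-\beta/8}\le e^{-D}$.
\end{proof}

\section{Proof of Theorem~\ref{theo:entry}}

We use the following case of the inequality of \citet{finner92}. Let $z=(z_{ab})$ have one coordinate, ranging over a countable set, for each unordered pair $\{a,b\}\subset\{1,\dots,q\}$. If $f_a$ depends only on $(z_{ab})_{b\ne a}$, then
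\begin{equation}\label{eq:finner}
\sum_z\prod_{a=1}^q|f_a|\le\prod_{a=1}^q\|f_a\|_2,
\end{equation}
where $\|f_a\|_2$ is the $\ell^2$ norm over the coordinates $(z_{ab})_{b\ne a}$.

\begin{proof}
Take $B=(D-2)/(q(q-1))$, so that $B'=(D-2)/2$ and $D/(2q^2)\le B\le D/2$. Let $J$ be the set of queried coordinates. Put $T_i=t-1$ if coordinate $i$ is the $t$-th query, and $T_i=m$ if $i\notin J$. This is a stopping time. Let $\pi_i(dx)=x_i^2\,\pi(dx)$ and
\[
Z_i=\int L_{T_i}(x)1\{A_{T_i}(x)\le B\}\,\pi_i(dx).
\]
We have $A_m(X)\wedge B\le\sum_{t=1}^m\ip{W_t}X^2\,1\{A_{t-1}(X)\le B\}$. Changing measure in the $t$-th term on $\FF_{t-1}$ and applying H\"older's inequality gives
\begin{equation}\label{eq:holder}
\E_\pi[A_m(X)\wedge B]\le\sum_{i=1}^N\E_0\big[1\{i\in J\}Z_i\big]
\le m^{1-1/q}\Big(\sum_{i=1}^N\E_0Z_i^q\Big)^{1/q}.
\end{equation}

Write $S$ for the sum of the pairwise inner products of $q$ vectors. Proposition~\ref{prop:key}(i) and Lemma~\ref{lemm:poly}, the latter with degree $D-2$, give
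\begin{equation}\label{eq:Zq}
\E_0Z_i^q\le2\sum_{j=0}^{D-2}\frac1{j!}\Big|\int S^j\,d\pi_i^{\otimes q}\Big| .
\end{equation}
Expand $S^j$ by the multinomial theorem, and then expand each inner product in coordinates. The terms are indexed by arrays $z=(z_{ab})$, where $z_{ab}$ is a word in the alphabet $\{1,\dots,N\}$ and the lengths $|z_{ab}|$ sum to $j$. For a word $w$, let $x^w$ be the product of the corresponding coordinates of $x$. For $j\le D-2$, the term of $\int S^j\,d\pi_i^{\otimes q}/j!$ indexed by $z$ equals $\prod_af_a$, where
\[
f_a=1\Big\{\sum_{b\ne a}|z_{ab}|\le D-2\Big\}\int\prod_{b\ne a}\frac{x^{z_{ab}}}{\sqrt{|z_{ab}|!}}\;\pi_i(dx).
\]
Summing first over the letters and then over the lengths, we find
\[
\|f_a\|_2^2=\sum_{d=0}^{D-2}\frac{(q-1)^d}{d!}\,\big\|\E[X_i^2X^{\otimes d}]\big\|^2 .
\]
The tensors $\E[X_i^2X^{\otimes d}]$, for $i=1,\dots,N$, are disjoint slices of $\E X^{\otimes(d+2)}$. By Assumption~\ref{assu:sym} they have equal norms, so each has squared norm at most $(d+2)!\,\ell_{d+2}/N$. Hence $\|f_a\|_2^2\le\varepsilon_q^2/N$.

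By \eqref{eq:finner} and \eqref{eq:Zq}, we get $\E_0Z_i^q\le2(\varepsilon_q/\sqrt N)^q$. Inserting this in \eqref{eq:holder} and using Markov's inequality,
\[
\PP_\pi(A_m(X)>B)\le\frac{2q^2}D\,m^{1-1/q}(2N)^{1/q}\frac{\varepsilon_q}{\sqrt N}=p .
\]
Since $B\le D/2$, Lemma~\ref{lemm:poly} again gives $\E\psi_B(Q)\le1+2\Lambda^2$. Lemma~\ref{lemm:test} completes the proof.
\end{proof}

\section{Proofs of Corollaries~\ref{coro:wigner} and~\ref{coro:sparse}}

\begin{proof}[Proof of Corollary~\ref{coro:wigner}]
Suppose that $|x_i|\le K$. Then $Q=\lambda^2(x^\top x')^2/(2n)$ lies in $[0,K^4n/2]$. Bernstein's inequality gives
\[
\PP(|x^\top x'|\ge t)\le2\exp\Big(-\frac{t^2}{2(n+K^2t/3)}\Big).
\]
As $\lambda<1$, there are constants $\gamma,\eta_0>0$ such that $\PP(Q\ge u)\le2e^{-(1+\gamma)u}$ for $0\le u\le\eta_0n$. Fix $\eta\in(0,\eta_0]$ and let $B=\eta n$. Since $\psi_B'(u)=e^{u\wedge B}$,
\[
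\E\psi_B(Q)=1+\int_0^\infty e^{u\wedge B}\,\PP(Q>u)\,du\le1+\frac2\gamma+K^4ne^{-\gamma\eta n}\le1+\frac3\gamma
\]
for all large $n$. Proposition~\ref{prop:key}(ii) now yields
\begin{equation}\label{eq:wig}
\PP_\pi(A_m(X)>\eta n)\le\frac{\sqrt{6m/\gamma}}{\eta n}.
\end{equation}
For $\eta=\eta_0$ and $m\le\gamma\eta_0^2n^2/24$, this is at most $1/2$. By Lemma~\ref{lemm:test}, a test whose level tends to zero then has power at most $1/2+o(1)$.

For the second claim, append the unit-norm query $\sqrt2\,\hat u\hat u^\top$. The captured energy is then at least $\lambda^2(\hat u^\top x)^4/(2n)$. If $m=o(n^2)$, the right side of \eqref{eq:wig} tends to zero for every fixed $\eta$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:sparse}]
Let $\rho=k/n$. The number $H$ of indices with $x_ix_i'\ne0$ is $\mathrm{Bin}(n,\rho^2)$, with mean $h=k^2/n$. Given this set of indices, $Q/\mu^2$ is the sum of all pairwise products of $H$ independent uniform signs. In particular, $\ell_1=0$.

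A polynomial $F$ of degree two in independent uniform signs satisfies $\|F\|_j\le(j-1)\|F\|_2$ for $j\ge2$ \citep[Theorem 9.21]{od14}. Therefore
\[
\E|Q|^j\le(\mu^2j)^j\,\E\big[H(H-1)H^{j-2}\big].
\]
For nonnegative nondecreasing $g$, the binomial law satisfies $\E[Hg(H)]\le h\,\E g(H+1)$. Two applications bound the last expectation by $h^2\,\E(H+2)^{j-2}$. The same inequality gives $\E(H+a)^r\le(h+a)\,\E(H+a+1)^{r-1}$ for $a\ge0$ and $r\ge1$. By induction, $\E(H+2)^{j-2}\le(h+j)^{j-2}$. Using $j^j/j!\le e^j$ and $\lambda^2=\mu^2h$, we conclude that
\[
\ell_j\le e^2\lambda^4\big(e\lambda^2+e\mu^2j\big)^{j-2},\qquad j\ge2 .
\]

Take $q=2$ for (a) and $q=\lceil\log(2N)\rceil$ for (b). Let $D$ be the largest even integer not exceeding $1/(4eq\mu^2)$. If $c$ is small enough, then $D\ge4$, $D\ge1/(8eq\mu^2)$ and $eq\lambda^2\le1/4$. It follows that
\[
\Lambda^2=\varepsilon^2\le\varepsilon_q^2\le e^2\lambda^4\sum_{j\ge2}j(j-1)2^{2-j}=16e^2\lambda^4 .
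\]
In case (a), Theorem~\ref{theo:main} applies with $p=O(\lambda^2\mu^2\sqrt m)$. In case (b), Theorem~\ref{theo:entry} applies with $p=O(\lambda^2\mu^2m\log^3n/n)$. In both cases $p$ and $\Lambda$ tend to zero uniformly as $c\to0$, so \eqref{eq:test} gives $\mathrm{TV}\le1/2$ for small $c$.

For (c), let $r=\lceil32\mu^{-2}\log(2n)\rceil+1$ and $n'=\lceil2r/\rho\rceil$. If $C$ is large enough, then $2r\le k$, and so $n'\le n$. Read all entries with $i<j\le n'$, which takes $O(r^2/\rho^2)$ queries. Reject $\PP_0$ if
\[
\sum_{i<j\le n'}y_iy_jY_{ij}\ge\frac\mu2\binom r2
\]
for some $y\in\{0,\pm1\}^{n'}$ with exactly $r$ nonzero entries. The level is at most $(2n)^r\exp(-\mu^2\binom r2/8)\le(2n)^{-r}$. Under $\PP_\pi$, Chernoff's bound shows that at least $r$ of $x_1,\dots,x_{n'}$ are nonzero with probability at least $1-e^{-r/4}$. In that case, choosing $y$ to agree with $x$ on the first $r$ of these indices shows that the test fails with conditional probability at most $\exp(-\mu^2\binom r2/8)$.
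\end{proof}

\end{document}
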